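\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\MP}{\mathcal{M}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\tb}{\mathbf{t}}
\DeclareMathOperator*{\res}{res}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title[Marked insertion and the edge of Macdonald processes]
{A marked Robinson--Schensted dynamics and the Airy process at the edge of Macdonald processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the first row of the Macdonald process with Plancherel specializations converges to the $\mathrm{Airy}_2$ process for all fixed $q,t\in[0,1)$. The same is true of the first column. To our knowledge, only one-point edge limits were available for generic $(q,t)$.

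The proof uses a randomized insertion on pairs of interlacing Young diagrams. The larger diagram follows the Macdonald process, and we call the difference of the two sizes the marker. We show that (1)~the marker stays within a bounded distance from the first row, and (2)~the law of the marker process does not depend on $t$. Taking $t=q$, we obtain a coupling of the first row with the longest increasing subsequence of a Poisson point process. The coupling holds along an entire down-right path, and the error at each point has a uniform exponential tail.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}\label{sub:overview}

Let $L(\ga,\tau)$ be the length of the longest increasing subsequence of a unit intensity Poisson process in the rectangle $[0,\ga]\times[0,\tau]$. The Robinson--Schensted (RS) correspondence identifies $L$ with the first row of a random Young diagram whose law is expressed through Schur functions. The one-point fluctuations of $L$ are Tracy--Widom \cite{BDJ}, and its fluctuations along down-right paths are described by the $\mathrm{Airy}_2$ process \cite{PS}, \cite{BO}, \cite{DNV}.

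Replacing Schur functions by Macdonald functions with parameters $(q,t)$ gives the Macdonald processes of Borodin--Corwin \cite{BC}. These are not determinantal, and it is a natural problem to decide whether their edge belongs to the same universality class. Borodin \cite{B} found observables of a Macdonald measure whose averages do not depend on one of the two parameters. This reduces \emph{one-point} edge asymptotics to the Schur case.

\emph{Multi-point} results have been confined to the boundary of the parameter square, where the edge is governed by an interacting particle system. In the Hall--Littlewood case $q=0$, the first column is a height function of the stochastic six vertex model \cite{BBW}. For that model Corwin--Dimitrov \cite{CD} proved tightness, and Dimitrov \cite{D} proved two-point convergence in a range of parameters. Aggarwal--Corwin--Hegde \cite{ACH} obtained convergence of the whole line ensemble using the characterization theorem of \cite{AH}. For generic $(q,t)$ the edge has no such autonomous description, all rows of the diagram interact, and the problem has to our knowledge remained open. (See \cite{G} for a recent law of large numbers for Macdonald coherent measures.) In this paper we solve it for the first row and the first column in the case of Plancherel specializations.

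\medskip

The idea we use is due to Matveev--Petrov \cite{MP}, who built on \cite{BP}. They regard an insertion algorithm as a Markov dynamics on interlacing diagrams, and allow it to be random. The transition probabilities must solve linear equations refining the skew Cauchy identity. At $t=0$ they found solutions in which every move propagates to the next level, and in which the first row evolves on its own.

For generic $t$ we look for an autonomous quantity of another kind. We enlarge the state of the Macdonald process by an auxiliary diagram, driven by a randomized insertion. The quantity which evolves on its own is then a \emph{random} approximation of the first row, and its evolution turns out not to involve $t$.

\subsection{Marked insertion}\label{sub:marked}

Fix $q,t\in[0,1)$ and set $\sigma=(1-q)/(1-t)$. Let $\rho_\tau$ be the Plancherel specialization of symmetric functions with $p_1(\rho_\tau)=\sigma\tau$ and $p_r(\rho_\tau)=0$ for $r\ge2$. A \emph{down-right sequence} is a collection of points $(\ga_i,\tau_i)$, $1\le i\le M$, with
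\[
\ga_1\ge\dots\ge\ga_M\ge0,\qquad 0\le\tau_1\le\dots\le\tau_M .
\]
The \emph{Macdonald process} $\MP_{q,t}$ on this sequence is the probability measure on $M$-tuples of Young diagrams $(\la^1,\dots,\la^M)$ with weights proportional to
\begin{equation}\label{process}
Q_{\la^1}(\rho_{\tau_1})
\prod_{i=1}^{M-1}\Big(\sum_\nu P_{\la^i/\nu}(\rho_{\ga_i-\ga_{i+1}})\,Q_{\la^{i+1}/\nu}(\rho_{\tau_{i+1}-\tau_i})\Big)
P_{\la^M}(\rho_{\ga_M}).
\end{equation}
Here $P$ and $Q$ are the Macdonald functions. The marginal law of $\la^i$ is proportional to $P_\la(\rho_{\ga_i})Q_\la(\rho_{\tau_i})$.

Let us describe the insertion for $0<q,t<1$. A \emph{state} is a pair $s=(\ka,\la)$ of interlacing diagrams,
\[
\la_1\ge\ka_1\ge\la_2\ge\ka_2\ge\dots,
\]
and its \emph{marker} is the number $x(s)=|\la|-|\ka|$. We use the coordinates
\begin{equation}\label{coordinates}
\ell_i=q^{-\la_i}t^{i-1},\qquad k_j=q^{-\ka_j}t^{j-1},\qquad i,j\ge1 .
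\end{equation}
In them the interlacing reads $\ell_1\ge k_1>tk_1\ge\ell_2\ge k_2>tk_2\ge\dots$. Two kinds of letters are inserted.

\smallskip

$\bullet$ \emph{Marked letters} arrive at rate $1$. Such a letter leaves $\ka$ unchanged and adds a box to row $i$ of $\la$ with probability
\begin{equation}\label{rate_g}
g_i=\frac{\prod_{n}(1-tk_n/\ell_i)}{\prod_{m\ne i}(1-\ell_m/\ell_i)} .
\end{equation}

$\bullet$ \emph{Unmarked letters} arrive at rate $t/(1-t)$. Such a letter adds a box to some row $j$ of $\ka$, and this move propagates to some row $i$ of $\la$. The pair $(i,j)$ occurs at rate
\begin{equation}\label{rate_b}
b_{ij}=\frac{tk_j}{\ell_i}\prod_{n\ne j}\frac{1-tk_n/\ell_i}{1-k_n/k_j}\prod_{m\ne i}\frac{1-\ell_m/k_j}{1-\ell_m/\ell_i}.
\end{equation}

\smallskip

Thus the marker counts the marked letters. The diagram $\la$ alone is a Markov chain, and $\MP_{q,t}$ is obtained by reweighting this chain and its time reversal (\S\ref{sub:marked_process}). After the reweighting the marker is no longer a Poisson process. Our first result identifies its law.

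\begin{theorem}\label{thm:marker}
Let $q,t\in[0,1)$. On any down-right sequence, a sample $(\la^1,\dots,\la^M)$ from $\MP_{q,t}$ can be coupled with integers $x^1,\dots,x^M$ so that:
\begin{enumerate}
\item The vector $(x^1,\dots,x^M)$ has the same law as the vector of first rows under $\MP_{q,0}$. In particular, its law does not depend on $t$.
\item We have $0\le x^i\le\la^i_1$. For each $z\ge1$ with $zt<1$ there is a constant $C=C(q,t,z)$ such that $\E z^{\la^i_1-x^i}\le C$ for all $i$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:marker} may be viewed as a multi-point version of the matching of \cite{B}.

\begin{remark}
The rates \eqref{rate_g}--\eqref{rate_b} have the Lagrange interpolation form of the probabilistic RS correspondences of Aigner--Frieden \cite{AF} and Frieden--Schreier-Aigner \cite{FS}; see also \cite{BK} for a recent related construction. Expressions like \eqref{rate_g} also occur in the fixed point formulas of Carlsson--Gorsky--Mellit \cite{CGM}. We claim no novelty for the form of these rates. What we add is the set of commutation relations in Theorem \ref{thm:relations}, which treat the two kinds of letters separately, and their consequences for the edge.
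\end{remark}

\subsection{Edge asymptotics}

The constant in Theorem \ref{thm:marker} does not depend on the sequence. Comparing an arbitrary $t$ with $t=q$ therefore gives the following.

\begin{theorem}\label{thm:coupling}
Let $q,t\in[0,1)$. There are $C,c>0$ depending only on $q$ and $t$ with the following property. On any down-right sequence, $\MP_{q,t}$ can be coupled with the Poisson point process so that
\[
\Prob\big(|\la^i_1-L(\ga_i,\tau_i)|\ge r\big)\le Ce^{-cr}\qquad\text{for all $i$ and all $r\ge0$}.
\]
The same holds, in another coupling, for the length of the first column of $\la^i$ and $L(\sigma\ga_i,\sigma\tau_i)$.
\end{theorem}

For fixed $\ga$, the measures \eqref{process} are the finite-dimensional distributions of a growing diagram $\la(\ga,\tau)$, $\tau\ge0$, which we take to be right continuous.

\begin{theorem}\label{thm:airy}
Let $q,t\in[0,1)$, and let $\mathcal A$ be the $\mathrm{Airy}_2$ process. As $n\to\infty$,
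\begin{equation}\label{airy}
\frac{\la_1(n,\,n+2yn^{2/3})-2n-2yn^{2/3}}{n^{1/3}}\ \longrightarrow\ \mathcal A(y)-y^2
\end{equation}
in distribution, in the topology of uniform convergence on compact sets of $y\in\mathbb R$. The same holds with $\la_1(\ga,\tau)$ replaced by the length of the first column of $\la(\ga/\sigma,\tau/\sigma)$.
\end{theorem}

\begin{remark}
The only asymptotic input to Theorem \ref{thm:airy} is the known limit of $L$. We use neither contour integral asymptotics nor Gibbs resampling. We do not obtain the limits of the rows below the first one, and we do not treat specializations other than the Plancherel ones.
\end{remark}

\subsection{Outline}

In \S\ref{sec:prelim} we collect the facts about Macdonald functions that we need. In \S\ref{sec:dynamics} we study the marked insertion and show that the marker is close to the first row. In \S\ref{sec:relations} we prove the commutation relations. The three theorems above are proved in \S\ref{sec:proofs}.

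\section{Macdonald processes}\label{sec:prelim}

In this section we fix notation and rewrite the weights \eqref{process} through two matrices. Until \S\ref{sub:proof_marker} we assume that $0<q,t<1$.

\subsection{Preliminaries}

Write $(a;q)_\infty=\prod_{r\ge0}(1-aq^r)$, $n(\la)=\sum_i(i-1)\la_i$, and $\tb=(1,t,t^2,\dots)$. A prime on a product means that each factor is divided by its value at empty diagrams. We recall the following formulas from \cite[Ch.~VI, \S6]{M}, written in the coordinates \eqref{coordinates}.

The principal specializations are
\begin{equation}\label{principal}
P_\la(\tb)=t^{n(\la)}\sideset{}{'}\prod_{i<j}\frac{(\ell_j/\ell_i;q)_\infty}{(t\ell_j/\ell_i;q)_\infty},
\qquad
Q_\la(\tb)=t^{n(\la)}\sideset{}{'}\prod_{i<j}\frac{(qt^{-1}\ell_j/\ell_i;q)_\infty}{(q\ell_j/\ell_i;q)_\infty}.
\end{equation}
With $f(a)=(ta;q)_\infty/(qa;q)_\infty$, the branching coefficient of a state $(\ka,\la)$ is
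\begin{equation}\label{psi}
\psi_{\la/\ka}=P_{\la/\ka}(1)=\prod_{i\le j}\frac{f(k_j/k_i)\,f(t^{-1}\ell_{j+1}/\ell_i)}{f(k_j/\ell_i)\,f(t^{-1}\ell_{j+1}/k_i)} .
\end{equation}
Finally, the Pieri rule for one box reads
\begin{equation}\label{pieri}
p_1\frac{P_\la}{P_\la(\tb)}=\sum_i u(\la,\la+\mathrm e_i)\frac{P_{\la+\mathrm e_i}}{P_{\la+\mathrm e_i}(\tb)},
\qquad
u(\la,\la+\mathrm e_i)=\prod_{m\ne i}\frac{1-t\ell_m/\ell_i}{1-\ell_m/\ell_i}.
\end{equation}
Evaluating \eqref{pieri} at $\tb$ shows that the row sums of the matrix $u$ are equal to $1/(1-t)$.

\subsection{Up and down matrices}

Set
\[
\m(\la)=P_\la(\tb)Q_\la(\tb),\qquad u^*(\nu,\la)=\frac{\m(\la)\,u(\la,\nu)}{\m(\nu)} .
\]
The skew Cauchy identity gives $\sum_\nu Q_{\nu/\la}(\rho_\tau)P_\nu=e^{\tau p_1}P_\la$. Together with \eqref{pieri} and the relation $Q_{\nu/\la}/P_{\nu/\la}=(Q_\nu/P_\nu)/(Q_\la/P_\la)$, this yields
\[
e^{\tau u}(\la,\nu)=Q_{\nu/\la}(\rho_\tau)\frac{P_\nu(\tb)}{P_\la(\tb)},
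\qquad
e^{\ga u^*}(\nu,\la)=P_{\nu/\la}(\rho_\ga)\frac{P_\la(\tb)}{P_\nu(\tb)} .
\]
The factors $P_\la(\tb)$ telescope in products of these matrices, so the weight \eqref{process} equals
\begin{equation}\label{process_u}
e^{\tau_1u}(\varnothing,\la^1)\prod_{i=1}^{M-1}\big(e^{(\ga_i-\ga_{i+1})u^*}e^{(\tau_{i+1}-\tau_i)u}\big)(\la^i,\la^{i+1})\;e^{\ga_Mu^*}(\la^M,\varnothing).
\end{equation}
The skew Cauchy identity for $\rho_\ga$ and $\rho_\tau$ becomes $e^{\tau u}e^{\ga u^*}=e^{\sigma\ga\tau}e^{\ga u^*}e^{\tau u}$. In particular,
\begin{equation}\label{heisenberg}
uu^*-u^*u=\sigma .
\end{equation}
It also shows that the total mass of \eqref{process} is $\exp\big(\sigma\sum_i\ga_i(\tau_i-\tau_{i-1})\big)$, where $\tau_0=0$. The weights and this mass are continuous in $(q,t)\in[0,1)^2$. Hence so is $\MP_{q,t}$, in total variation.

\section{The marked dynamics}\label{sec:dynamics}

In this section we lift $u$ and $u^*$ to matrices indexed by states, and use the lifts to attach a marker to the Macdonald process.

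\subsection{Four matrices}

Let $T_i$ add a box to row $i$ of $\la$, and let $S_j$ add a box to row $j$ of $\ka$. In the coordinates \eqref{coordinates} these are the shifts $\ell_i\mapsto\ell_i/q$ and $k_j\mapsto k_j/q$. Put
\[
G(z)=\prod_{m\ge1}\frac{1-tk_m/z}{1-\ell_m/z},\qquad R(z)=\prod_{m\ge1}\frac{1-\ell_m/z}{1-k_m/z}.
\]
The tails of these products telescope, so $G$ and $R$ are rational functions. Both are equal to $1$ at infinity. The function $G$ has a simple zero at $0$, and $R(0)$ is finite and nonzero.

For a rational function $F$, we write $\res_aF$ for the residue of $F(z)\,dz/z$ at $z=a$. If $F$ is finite at $0$ and $\infty$, then
\begin{equation}\label{residue}
\sum_{a\in\mathbb C\setminus\{0\}}\res_aF=F(\infty)-F(0).
\end{equation}
Define
\begin{align*}
g_i&=\res_{\ell_i}G=\frac{\prod_n(1-tk_n/\ell_i)}{\prod_{m\ne i}(1-\ell_m/\ell_i)},
&
g_i^*&=\res_{\ell_i}\frac1R=\frac{\prod_n(1-k_n/\ell_i)}{\prod_{m\ne i}(1-\ell_m/\ell_i)},
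\\
r_j&=\res_{k_j}R=\frac{\prod_m(1-\ell_m/k_j)}{\prod_{n\ne j}(1-k_n/k_j)},
&
r_j^*&=\res_{tk_j}\frac1G=\frac{\prod_m(1-t^{-1}\ell_m/k_j)}{\prod_{n\ne j}(1-k_n/k_j)},
\end{align*}
and
\[
w(z,v)=-\frac{tv^2}{(z-v)(z-tv)} .
\]

\begin{definition}
The matrices $A,B,A^*,B^*$ have the following entries, with all coefficients evaluated at $s$, and are zero otherwise:
\begin{align*}
A(s,T_is)&=g_i, & B(s,S_jT_is)&=w(\ell_i,k_j)\,g_i\,r_j,\\
A^*(s,T_i^{-1}s)&=g_i^*, & B^*(s,S_j^{-1}T_i^{-1}s)&=w(\ell_i,k_j)\,g_i^*\,r_j^* .
\end{align*}
We set $U=A+B$ and $U^*=A^*+B^*$.
\end{definition}

In $B$ and $B^*$ the two factors in the denominator of $w$ cancel against factors in the numerators, and it is understood that this cancellation is performed. For $B$ the result is \eqref{rate_b}. Note that $A$ raises the marker by one, $A^*$ lowers it by one, and $B,B^*$ preserve it.

\begin{remark}[Generic points]\label{rmk:generic}
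All identities between these coefficients will be checked at a generic point. Namely, choose $N$ larger than the number of rows of the diagrams and than the fixed indices involved. Regard $\ell_1,\dots,\ell_N,k_1,\dots,k_N$ as independent variables, and keep $\ell_m=k_m=t^{m-1}$ for $m>N$. Sums over $i$ or $j$ run over all positive integers, and only the terms with $i\le N+1$ or $j\le N$ contribute.

Apart from monomials, the only denominators of the matrix entries are $\ell_i-\ell_m$ and $k_j-k_n$. Suppose that $q$ and $t$ are multiplicatively independent. Then these denominators do not vanish for any integer sequences $\ka,\la$, interlacing or not, so generic identities can be specialized. The remaining values of $q,t$ are reached by continuity, because at a state the sequences $\ell$ and $k$ are strictly decreasing.
\end{remark}

\begin{lemma}\label{lem:positive}
Let $s$ be a state. The entries of $A,B,A^*,B^*$ leading from $s$ are nonnegative, and they vanish if the target pair does not interlace.
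\end{lemma}

\begin{proof}
Perturb the coordinates with indices up to $N$ so that the interlacing inequalities between them become strict. Counting negative factors gives $g_i,g_i^*>0$ and $r_j,r_j^*<0$. Also $w(\ell_i,k_j)<0$, since $\ell_i\notin[tk_j,k_j]$. Nonnegativity follows by continuity.

The pair $T_is$ fails to interlace when $\la_i=\ka_{i-1}$, and then the factor $1-tk_{i-1}/\ell_i$ of $g_i$ vanishes. The pair $S_jT_is$ fails to interlace in two cases. In the first, $\la_i=\ka_{i-1}$ and $j\ne i-1$, so the same factor is not cancelled by $w$. In the second, $\ka_j=\la_j$ and $i\ne j$, so the factor $1-\ell_j/k_j$ of $r_j$ vanishes and is not cancelled. For the inverse shifts, argue in the same way with the factor $1-k_i/\ell_i$ of $g_i^*$ (the case $\la_i=\ka_i$) and the factor $1-t^{-1}\ell_{j+1}/k_j$ of $r_j^*$ (the case $\ka_j=\la_{j+1}$).
\end{proof}

From now on the four matrices are indexed by states. Each of their rows and columns has finitely many nonzero entries. By \eqref{residue}, $\sum_ig_i=1$.

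We will need to know how the coefficients change under shifts. Put
\[
\chi(a,b)=\frac{a-b}{a-qb}.
\]
In each of the following ratios only one linear factor changes. The first two lines hold for $i\ne m$ and $j\ne n$, and the last two hold for all $i,j$:
\begin{equation}\label{table}
\begin{aligned}
g_i(T_m^{-1}s)/g_i(s)&=\chi(\ell_i,\ell_m), & g_m^*(T_is)/g_m^*(s)&=q\chi(\ell_i,\ell_m),\\
r_j(S_n^{-1}s)/r_j(s)&=\chi(k_j,k_n), & r_n^*(S_js)/r_n^*(s)&=q\chi(k_j,k_n),\\
g_i(S_j^{-1}s)/g_i(s)&=1/\chi(\ell_i,tk_j), & r_j^*(T_is)/r_j^*(s)&=1/\big(q\chi(\ell_i,tk_j)\big),\\
r_j(T_i^{-1}s)/r_j(s)&=1/\chi(k_j,\ell_i), & g_i^*(S_js)/g_i^*(s)&=1/\big(q\chi(k_j,\ell_i)\big).
\end{aligned}
\end{equation}

\subsection{Main equations}

For a state $s=(\ka,\la)$ set
\[
\m(s)=\psi_{\la/\ka}\,P_\ka(t,t^2,\dots)\,Q_\la(\tb)>0 .
\]
By the branching rule, $\sum_\ka\m(\ka,\la)=\m(\la)$. Multiply \eqref{principal} and \eqref{psi}, and use
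\[
f(a)\frac{(a;q)_\infty}{(ta;q)_\infty}=f(a/t)\frac{(qa/t;q)_\infty}{(qa;q)_\infty}=1-a .
\]
This gives
\begin{equation}\label{m_formula}
\m(s)=t^{\sum_i((i-1)\la_i+i\ka_i)}
\sideset{}{'}\prod_{i<j}\Big(1-\frac{\ell_j}{\ell_i}\Big)\Big(1-\frac{k_j}{k_i}\Big)\frac{(qt^{-1}\ell_j/k_i;q)_\infty}{(\ell_j/k_i;q)_\infty}
\ \sideset{}{'}\prod_{i\le j}\frac{(qk_j/\ell_i;q)_\infty}{(tk_j/\ell_i;q)_\infty}.
\end{equation}

\begin{proposition}\label{prop:adjoint}
For all states $s,s'$,
\[
\m(s)A(s,s')=\m(s')A^*(s',s),\qquad \m(s)B(s,s')=\m(s')B^*(s',s).
\]
\end{proposition}

\begin{proof}
Formula \eqref{m_formula} is continuous in the coordinates near any state, so we may work at a generic point. It gives
\begin{align*}
\frac{\m(T_is)}{\m(s)}&=t^{i-1}\prod_{m<i}\frac{(1-\frac{\ell_i}{q\ell_m})(1-\frac{\ell_i}{tk_m})}{(1-\frac{\ell_i}{\ell_m})(1-\frac{\ell_i}{qk_m})}
\prod_{m>i}\frac{1-\frac{q\ell_m}{\ell_i}}{1-\frac{\ell_m}{\ell_i}}
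\prod_{m\ge i}\frac{1-\frac{tk_m}{\ell_i}}{1-\frac{qk_m}{\ell_i}},\\
\frac{\m(S_js)}{\m(s)}&=t^{j}\prod_{m<j}\frac{1-\frac{k_j}{qk_m}}{1-\frac{k_j}{k_m}}
\prod_{m\le j}\frac{1-\frac{k_j}{\ell_m}}{1-\frac{tk_j}{q\ell_m}}
\prod_{m>j}\frac{(1-\frac{qk_m}{k_j})(1-\frac{\ell_m}{k_j})}{(1-\frac{k_m}{k_j})(1-\frac{q\ell_m}{tk_j})}.
\end{align*}
Apply $1-a=-a(1-1/a)$ to each factor in the finite products. This produces $t^{-(i-1)}$ in the first line and $q^{-(j-1)}(q/t)^j$ in the second. Therefore
\[
\frac{\m(T_is)}{\m(s)}=\frac{g_i(s)}{g_i^*(T_is)},\qquad
\frac{\m(S_js)}{\m(s)}=\frac{q\,r_j(s)}{r_j^*(S_js)} .
\]
The first formula is the claim for $A$.

Now let $s'=S_jT_is$. By \eqref{table},
\[
r_j(T_is)=\chi(k_j,\ell_i/q)\,r_j(s),\qquad g_i^*(T_is)=q\chi(k_j,\ell_i/q)\,g_i^*(s').
\]
Hence
\[
\frac{\m(s')}{\m(s)}=\frac{g_i(s)}{g_i^*(T_is)}\cdot\frac{q\,r_j(T_is)}{r_j^*(s')}=\frac{g_i(s)\,r_j(s)}{g_i^*(s')\,r_j^*(s')} .
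\]
Since $w$ is homogeneous of degree $0$, the value $w(\ell_i,k_j)$ is the same at $s$ and $s'$. This proves the claim for $B$.
\end{proof}

\begin{proposition}\label{prop:lump}
For every state $(\ka,\la)$ and every diagram $\nu$,
\[
\sum_{\ka'}U\big((\ka,\la),(\ka',\nu)\big)=u(\la,\nu),\qquad
\sum_{\ka'}U^*\big((\ka,\la),(\ka',\nu)\big)=u^*(\la,\nu).
\]
In other words, $U$ and $U^*$ act on functions of $\la$ as $u$ and $u^*$.
\end{proposition}

\begin{proof}
The function $v\mapsto w(\ell_i,v)R(v)$ equals $-1$ at infinity and $0$ at the origin. Its poles are the points $k_j$ and the point $\ell_i/t$. By \eqref{residue},
\[
1+\sum_jw(\ell_i,k_j)\,r_j=\frac{R(\ell_i/t)}{1-t}=\frac{\prod_{m\ne i}(1-t\ell_m/\ell_i)}{\prod_n(1-tk_n/\ell_i)} .
\]
Multiplying by $g_i$, we get $u(\la,\la+\mathrm e_i)$.

Similarly, $z\mapsto w(\ell_i,z/t)/G(z)$ equals $-1$ at infinity and $0$ at the origin, and its poles are the points $tk_j$ and the point $t\ell_i$. Thus
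\[
1+\sum_jw(\ell_i,k_j)\,r_j^*=\frac1{(1-t^{-1})\,G(t\ell_i)}=\frac{\prod_{m\ne i}(1-t^{-1}\ell_m/\ell_i)}{\prod_n(1-k_n/\ell_i)} .
\]
After multiplication by $g_i^*$ the dependence on $\ka$ disappears. To identify the result, sum the equality $\m(s)U(s,s')=\m(s')U^*(s',s)$ over the inner diagrams of both $s$ and $s'$. This gives exactly the definition of $u^*$.
\end{proof}

In particular, the row sums of $B$ are $1/(1-t)-1=t/(1-t)$, as stated in \S\ref{sub:marked}.

\subsection{The marked Macdonald process}\label{sub:marked_process}

\begin{definition}
The \emph{marked Macdonald process} on a down-right sequence is the probability measure on $M$-tuples of states $s^i=(\ka^i,\la^i)$ with weights proportional to
\begin{equation}\label{marked}
e^{\tau_1U}(\varnothing,s^1)\prod_{i=1}^{M-1}\big(e^{(\ga_i-\ga_{i+1})U^*}e^{(\tau_{i+1}-\tau_i)U}\big)(s^i,s^{i+1})\;e^{\ga_MU^*}(s^M,\varnothing).
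\end{equation}
Here $\varnothing$ is the state with two empty diagrams. We write $x^i=x(s^i)$.
\end{definition}

\begin{proposition}\label{prop:marginals}
Under the marked Macdonald process, $(\la^1,\dots,\la^M)$ has the law $\MP_{q,t}$. For each $i$, the conditional law of $\ka^i$ given $\la^i=\la$ is $\m(\ka,\la)/\m(\la)$.
\end{proposition}

\begin{proof}
The weights are nonnegative by Lemma \ref{lem:positive}. The indicator of the state $\varnothing$ is a function of $\la$, because $\la=\varnothing$ forces $\ka=\varnothing$. Sum \eqref{marked} over the inner diagrams, from right to left. By Proposition \ref{prop:lump} the result is \eqref{process_u}.

The marginal weight of $s^i=s$ has the form $X(\varnothing,s)\,Y(s,\varnothing)$, where $X$ and $Y$ are products of exponentials of $U$ and $U^*$. By Proposition \ref{prop:adjoint}, $X(\varnothing,s)=\m(s)X'(s,\varnothing)$ for another such product $X'$. By Proposition \ref{prop:lump}, both $X'(s,\varnothing)$ and $Y(s,\varnothing)$ depend only on $\la$. The second claim follows.
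\end{proof}

We next show that the marker is close to the first row, whatever the diagram $\la$ is. Set
\[
\theta=\max(q,t),\qquad \eta=\prod_{r\ge0}(\theta t^r;q)_\infty\in(0,1].
\]

\begin{lemma}\label{lem:tail}
Fix $\la$, and let $\ka$ have the law $\m(\ka,\la)/\m(\la)$. Then $0\le x\le\la_1$, and for $1\le z<1/t$ we have
\begin{equation}\label{tail}
\E z^{\la_1-x}\le\prod_{j\ge1}\Big(1+\eta^{-6}\frac{zt^j}{1-zt^j}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Put $d_j=\ka_j-\la_{j+1}\ge0$, so that $\la_1-x=\sum_jd_j$. Let $\ka^\circ=(\la_2,\la_3,\dots)$. We pass from $\ka^\circ$ to $\ka$ by changing one row at a time. All intermediate pairs are states.

The factors of \eqref{m_formula} which contain a given $k_j$ form six families. Four of them are in the numerator:
\[
1-\frac{k_j}{k_i}\ \ (i<j),\qquad 1-\frac{k_i}{k_j}\ \ (i>j),\qquad
\Big(\frac{qk_j}{\ell_i};q\Big)_\infty\ \ (i\le j),\qquad \Big(\frac{q\ell_i}{tk_j};q\Big)_\infty\ \ (i>j).
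\]
The other two are in the denominator: $(tk_j/\ell_i;q)_\infty$ for $i\le j$, and $(\ell_i/k_j;q)_\infty$ for $i>j$. By interlacing, the arguments in each family are at most $\theta,\theta t,\theta t^2,\dots$, in the order of distance from $j$. So the product over each family lies in $[\eta,1]$.

Consequently, changing row $j$ multiplies $\m$ by at most $\eta^{-6}t^{jd_j}$, and
\[
\frac{\m(\ka,\la)}{\m(\la)}\le\frac{\m(\ka,\la)}{\m(\ka^\circ,\la)}\le\prod_{j\colon d_j>0}\eta^{-6}t^{jd_j}.
\]
Multiply by $z^{\sum_jd_j}$ and sum over all finitely supported sequences $d_j\ge0$.
\end{proof}

\section{Commutation relations}\label{sec:relations}

In this section we refine the identity \eqref{heisenberg} according to the type of the letters.

\subsection{Statement and discussion}

\begin{theorem}\label{thm:relations}
Let $c_t=(1-q)t/(1-t)$. As matrices indexed by states,
\begin{align}
AA^*&=q\,A^*A+(1-q),\label{rel1}\\
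AB^*&=B^*A,\qquad BA^*=A^*B,\label{rel2}\\
BB^*&=B^*B+(1-q)A^*A+c_t.\label{rel3}
\end{align}
\end{theorem}

\begin{remark}\label{rmk:local}
These identities play the role of the main equations of \cite{MP}, and they define a randomized local rule for a growth diagram. The rule replaces a down step followed by an up step with an up step followed by a down step, keeping the two end states.

The marks are updated first. If both steps are marked, then they both remain marked with probability $q$, and both become unmarked otherwise. In all other cases each step keeps its mark. The new middle state is then chosen with probability proportional to its weight. In addition, new pairs of steps are created, marked ones at rate $1-q$ and unmarked ones at rate $c_t$.

The marked steps thus evolve without reference to the diagrams or to $t$. Their rule is that of the deformed polynuclear growth model of Aggarwal--Borodin--Wheeler \cite{ABW}. This is the mechanism behind Theorem \ref{thm:marker}.
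\end{remark}

\subsection{Proof of Theorem \ref{thm:relations}}

We work at a generic point and compare the coefficients of each shift. Terms in which no row is moved twice agree individually, and the other terms add up to sums of residues. This kind of argument is familiar from representations of quantum algebras by difference operators \cite{GKLO}. Coefficients written without an argument are evaluated at $s$.

\medskip\noindent\textbf{Step 1. Auxiliary identities.}
Define
\begin{align*}
\Phi(z)&=\frac{G(z)}{R(z/q)}=\prod_m\frac{(1-tk_m/z)(1-qk_m/z)}{(1-\ell_m/z)(1-q\ell_m/z)},\\
\Psi(v)&=\frac{R(v)}{G(tv/q)}=\prod_m\frac{(1-\ell_m/v)(1-qt^{-1}\ell_m/v)}{(1-k_m/v)(1-qk_m/v)}.
\end{align*}
Then $\Phi(\infty)=\Psi(\infty)=1$ and $\Phi(0)=0$, while $\Psi$ has a simple pole at $0$.

From the definitions, $g_i^*(T_is)=(1-q)/R(\ell_i/q)$ and $g_i(T_i^{-1}s)=(1-q^{-1})G(q\ell_i)$. Likewise, $r_j^*(S_js)=(1-q)/G(tk_j/q)$ and $r_j(S_j^{-1}s)=(1-q^{-1})R(qk_j)$. Therefore
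\begin{equation}\label{diag}
\begin{aligned}
g_i\,g_i^*(T_is)&=(1-q)\res_{\ell_i}\Phi, & q\,g_i^*\,g_i(T_i^{-1}s)&=-(1-q)\res_{q\ell_i}\Phi,\\
r_j\,r_j^*(S_js)&=(1-q)\res_{k_j}\Psi, & q\,r_j^*\,r_j(S_j^{-1}s)&=-(1-q)\res_{qk_j}\Psi .
\end{aligned}
\end{equation}
We also introduce the function
\begin{equation}\label{V}
V(z,v):=-\frac{tv^2}{(z-v)(qz-tv)}=\frac{w(z,v)}{q\chi(qz,tv)}=\frac{w(qz,v)}{\chi(v,z)} .
\end{equation}
The functions $V$, $w$, $\chi$ are homogeneous of degree $0$, and we use this together with \eqref{V} without further comment. Put
\[
V_j(z)=V(z/q,k_j),\qquad V^i(v)=V(\ell_i,v).
\]
The poles of $V_j$ are $qk_j$ and $tk_j$, which are zeros of $\Phi$. Moreover, $V_j(\infty)=0$ and $V_j(0)$ is finite. The poles of $V^i$ are $\ell_i$ and $q\ell_i/t$, which are zeros of $\Psi$. Moreover, $V^i(\infty)=-1$ and $V^i$ has a double zero at $0$.

\medskip\noindent\textbf{Step 2. Relation \eqref{rel1}.}
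For $i\ne m$, by \eqref{table} the coefficient of $T_iT_m^{-1}$ is $q\chi(\ell_i,\ell_m)g_ig_m^*$ in $AA^*$, and it is $\chi(\ell_i,\ell_m)g_ig_m^*$ in $A^*A$. By \eqref{diag} and \eqref{residue}, the diagonal entry of $AA^*-qA^*A$ is
\[
(1-q)\sum_i\Big(\res_{\ell_i}+\res_{q\ell_i}\Big)\Phi=1-q .
\]

\medskip\noindent\textbf{Step 3. Relations \eqref{rel2}.}
For $i\ne m$, by \eqref{table} the coefficient of $T_iT_m^{-1}S_j^{-1}$ in both $AB^*$ and $B^*A$ is
\[
g_i\,w(\ell_m,k_j)\,g_m^*\,r_j^*\,\frac{\chi(\ell_i,\ell_m)}{\chi(\ell_i,tk_j)} .
\]
The remaining shifts are the $S_j^{-1}$. Row $i$ contributes the following terms to the coefficient of $S_j^{-1}$ in $AB^*$ and in $B^*A$, respectively:
\begin{align*}
g_i\,g_i^*(T_is)\,r_j^*\,\frac{w(\ell_i/q,k_j)}{q\chi(\ell_i,tk_j)}&=(1-q)\,r_j^*\res_{\ell_i}(\Phi V_j),\\
g_i^*\,g_i(T_i^{-1}s)\,r_j^*\,\frac{w(\ell_i,k_j)}{\chi(q\ell_i,tk_j)}&=-(1-q)\,r_j^*\res_{q\ell_i}(\Phi V_j).
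\end{align*}
The function $\Phi V_j$ has no other poles, and it vanishes at $0$ and $\infty$. By \eqref{residue}, the two sums over $i$ are equal. So $AB^*=B^*A$. Taking adjoints by means of Proposition \ref{prop:adjoint} gives $BA^*=A^*B$.

\medskip\noindent\textbf{Step 4. Off-diagonal entries of \eqref{rel3}.}
Let the step of $B$ be $S_jT_i$ and the step of $B^*$ be $S_n^{-1}T_m^{-1}$. There are three cases.

\smallskip

\textbf{a)} Let $i\ne m$ and $j\ne n$. By \eqref{table}, the coefficient in both $BB^*$ and $B^*B$ is
\[
w(\ell_i,k_j)g_ir_j\cdot w(\ell_m,k_n)g_m^*r_n^*\cdot\frac{\chi(\ell_i,\ell_m)\,\chi(k_j,k_n)}{\chi(k_j,\ell_m)\,\chi(\ell_i,tk_n)} .
\]

\textbf{b)} Let $i=m$ and $j\ne n$, so that the total shift is $S_jS_n^{-1}$. Put $K=\chi(k_j,k_n)\,r_jr_n^*$. Row $i$ contributes to $BB^*$ and to $B^*B$, respectively,
\begin{align*}
qK\,g_i\,g_i^*(T_is)\,\frac{w(\ell_i,k_j)}{q\chi(k_j,\ell_i/q)}\,\frac{w(\ell_i/q,k_n)}{q\chi(\ell_i,tk_n)}&=(1-q)K\res_{\ell_i}(\Phi V_jV_n),\\
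K\,g_i^*\,g_i(T_i^{-1}s)\,\frac{w(q\ell_i,k_j)}{\chi(k_j,\ell_i)}\,\frac{w(\ell_i,k_n)}{\chi(q\ell_i,tk_n)}&=-(1-q)K\res_{q\ell_i}(\Phi V_jV_n).
\end{align*}
The function $\Phi V_jV_n$ has no other poles, and it vanishes at $0$ and $\infty$. So the two sums over $i$ are equal.

\smallskip

\textbf{c)} Let $i\ne m$ and $j=n$, so that the total shift is $T_iT_m^{-1}$. Put $K=\chi(\ell_i,\ell_m)\,g_ig_m^*$. By Step 2, this is the coefficient of the same shift in $A^*A$. Row $j$ of $\ka$ contributes to $BB^*$ and to $B^*B$, respectively,
\begin{align*}
qK\,r_j\,r_j^*(S_js)\,\frac{w(\ell_i,k_j)}{q\chi(\ell_i,tk_j/q)}\,\frac{w(\ell_m,k_j/q)}{q\chi(k_j,\ell_m)}&=(1-q)K\res_{k_j}(\Psi V^iV^m),\\
K\,r_j^*\,r_j(S_j^{-1}s)\,\frac{w(\ell_i,qk_j)}{\chi(\ell_i,tk_j)}\,\frac{w(\ell_m,k_j)}{\chi(qk_j,\ell_m)}&=-(1-q)K\res_{qk_j}(\Psi V^iV^m).
\end{align*}
The function $\Psi V^iV^m$ has no other poles. It equals $1$ at infinity and $0$ at the origin. By \eqref{residue}, the coefficient of $T_iT_m^{-1}$ in $BB^*-B^*B$ is $(1-q)K$.

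\medskip\noindent\textbf{Step 5. The diagonal of \eqref{rel3}.}
By Step 4, the matrix $D=BB^*-B^*B-(1-q)A^*A$ is diagonal. By \eqref{rel1} and \eqref{rel2},
\[
UU^*-U^*U=D+(1-q).
\]
Apply both sides to the constant function $1$. By Proposition \ref{prop:lump} and \eqref{heisenberg}, the left-hand side gives the constant $\sigma$. Hence $D=\sigma-(1-q)=c_t$, and Theorem \ref{thm:relations} is proved. \qed

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The law of the marker}

The parameter $t$ enters Theorem \ref{thm:relations} only through the constant $c_t$. We now show that this constant affects only the normalization of \eqref{marked}.

\begin{proposition}\label{prop:independent}
Fix $q\in(0,1)$ and a down-right sequence. The law of $(x^1,\dots,x^M)$ under the marked Macdonald process is the same for all $t\in(0,1)$.
\end{proposition}

\begin{proof}
For a word $X$ in the letters $A,B,A^*,B^*$, let $\langle X\rangle_t=X(\varnothing,\varnothing)$. Then $\langle1\rangle_t=1$. No down step starts at $\varnothing$, and no up step ends at $\varnothing$. So $\langle X\rangle_t=0$ if $X$ begins with a starred letter or ends with an unstarred one. The relations \eqref{rel1}--\eqref{rel3} move starred letters to the left of unstarred ones. Therefore these properties and the relations determine $\langle X\rangle_t$ for every word $X$.

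Let $t<t'$ and $\delta=c_{t'}-c_t>0$. Consider the matrices $Y,Y^*$ indexed by $\mathbb Z_{\ge0}$ with nonzero entries $Y(r,r+1)=1$ and $Y^*(r,r-1)=r\delta$. They satisfy $YY^*-Y^*Y=\delta$. Take $A,B,A^*,B^*$ with parameter $t$ and form
\[
A\otimes1,\qquad B\otimes1+1\otimes Y,\qquad A^*\otimes1,\qquad B^*\otimes1+1\otimes Y^* .
\]
These four matrices satisfy \eqref{rel1}--\eqref{rel3} with the constant $c_{t'}$. They also have the vanishing properties above with respect to the index $(\varnothing,0)$. So the diagonal entry at $(\varnothing,0)$ of any word in them equals the corresponding value $\langle X\rangle_{t'}$.

Now take $z_1,\dots,z_M$ on the unit circle, and put $\zeta_i=z_iz_{i+1}\cdots z_M$. The marker is raised by $A$ and lowered by $A^*$. Hence the sum of the weights \eqref{marked} multiplied by $\prod_iz_i^{x^i}$ is
\[
Z_t(z)=\Big\langle e^{\tau_1(\zeta_1A+B)}\prod_{i=2}^{M}\Big(e^{(\ga_{i-1}-\ga_i)(\zeta_i^{-1}A^*+B^*)}e^{(\tau_i-\tau_{i-1})(\zeta_iA+B)}\Big)\,e^{\ga_M(A^*+B^*)}\Big\rangle_t ,
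\]
where the factors are ordered by increasing $i$. This is a power series in the increments of $\ga$ and $\tau$. It converges absolutely, being dominated by the total mass $Z_t(1,\dots,1)$.

Compute $Z_{t'}(z)$ with the tensor product matrices. Each exponential splits into its two tensor factors, so $Z_{t'}(z)=Z_t(z)\,Z'$. Here $Z'$ is the $(0,0)$ entry of a product of exponentials of $Y$ and $Y^*$, and it does not depend on $z$. Thus the characteristic function $Z_t(z)/Z_t(1,\dots,1)$ is the same for $t$ and $t'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:marker}}\label{sub:proof_marker}

First let $0<q,t<1$, and take the marked Macdonald process. By Proposition \ref{prop:marginals} its diagrams $\la^i$ have the law $\MP_{q,t}$. The same proposition and Lemma \ref{lem:tail} give part (2), with $C$ equal to the right-hand side of \eqref{tail}.

By Proposition \ref{prop:independent}, we may find the law of $(x^i)$ by letting $t\searrow0$ with $q$ fixed. In this limit $\eta$ stays bounded away from zero, so the right-hand side of \eqref{tail} with $z=2$ tends to $1$. Hence $\Prob(x^i\ne\la^i_1)\to0$. Since $\MP_{q,t}\to\MP_{q,0}$, part (1) follows.

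For $t=0$ we simply take $x^i=\la^i_1$. For $q=0$ and $t>0$, let $q\searrow0$ in the couplings just constructed. They form a tight family, because $\MP_{q,t}\to\MP_{0,t}$ and $0\le x^i\le\la^i_1$. Any subsequential limit satisfies (1), since $\MP_{q,0}\to\MP_{0,0}$. It satisfies (2) by Fatou's lemma, since $\eta$ again stays bounded away from zero. \qed

\subsection{Proof of Theorem \ref{thm:coupling}}

For $t=q$ the Macdonald functions are the Schur functions, and $\sigma=1$. Then $\MP_{q,q}$ is the joint law of the RS shapes of a unit intensity Poisson process in the rectangles $[0,\ga_i]\times[0,\tau_i]$, see \cite{BO}. In particular, its first rows are distributed as the numbers $L(\ga_i,\tau_i)$.

Apply Theorem \ref{thm:marker} to the parameters $(q,t)$ and to the parameters $(q,q)$. The two vectors of markers have the same law, so the two couplings can be glued along them. In the resulting coupling
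\[
\la^i_1-L(\ga_i,\tau_i)=(\la^i_1-x^i)-\big(L(\ga_i,\tau_i)-x^i\big).
\]
Both terms in parentheses are nonnegative. Fix $z>1$ with $z\max(q,t)<1$. By part (2) of Theorem \ref{thm:marker} and Markov's inequality, each term is at least $r$ with probability at most $Cz^{-r}$. This proves the first claim.

For the second claim we use the Macdonald automorphism $\omega_{q,t}$ \cite[Ch.~VI, \S\S5, 7]{M}. It sends $P_{\la/\nu}(\,\cdot\,;q,t)$ to $Q_{\la'/\nu'}(\,\cdot\,;t,q)$, sends $Q_{\la/\nu}(\,\cdot\,;q,t)$ to $P_{\la'/\nu'}(\,\cdot\,;t,q)$, and sends $p_1$ to $\sigma p_1$. Thus the specialization $\rho_\tau$ turns into the one with $p_1=\tau$, which is $\rho_{\sigma\tau}$ for the parameters $(t,q)$. Exchanging $P$ and $Q$ does not change \eqref{process}, as the ratios $Q_\la/P_\la$ telescope. So the transposed diagrams have the law $\MP_{t,q}$ on the sequence $(\sigma\ga_i,\sigma\tau_i)$, and the first claim applies to them. \qed

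\subsection{Proof of Theorem \ref{thm:airy}}

We use the following known result. With $L$ in place of $\la_1$, the convergence \eqref{airy} holds in distribution, uniformly on compact sets. This is the top line case of the convergence of planar Poisson last passage percolation to the Airy line ensemble, proved by Dauvergne--Nica--Vir\'ag \cite{DNV}.

Fix $a>0$. Apply Theorem \ref{thm:coupling} to the down-right sequence consisting of the points $(n,\tau)$, where $\tau$ runs over the integers with $|\tau-n|\le2an^{2/3}+1$. By a union bound,
\[
\max_\tau\big|\la_1(n,\tau)-L(n,\tau)\big|\le c^{-1}\log n
\]
with probability $1-O(n^{-1/3})$.

Both $\la_1(n,\tau)$ and $L(n,\tau)$ are nondecreasing in $\tau$. Hence on the same event, for all real $\tau$ with $|\tau-n|\le2an^{2/3}$,
\[
L(n,\lfloor\tau\rfloor)-c^{-1}\log n\le\la_1(n,\tau)\le L(n,\lceil\tau\rceil)+c^{-1}\log n .
\]
Subtract the centering in \eqref{airy} and divide by $n^{1/3}$. The rescaled $L$ converges uniformly on compact sets to a continuous process. So the two bounds differ from it by $o(1)$ in probability, uniformly in $|y|\le a$. This proves \eqref{airy}. The statement about the first column follows in the same way from the second claim of Theorem \ref{thm:coupling}. \qed

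\end{document}
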